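# Ground state energy of the weakly doped quantum Hall ferromagnet

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study spin-½ electrons with Coulomb repulsion in the lowest Landau level, in infinite volume and at filling factor $1-\delta$. For $\delta\to0$ and Zeeman coupling $O(|\delta|^{3/2})$, we determine the ground state energy per flux quantum up to $o(|\delta|^{3/2})$. The coefficient of $|\delta|^{3/2}$ is strictly positive. It is the minimum of a classical Coulomb and Zeeman energy over holomorphic spin textures, and ground states converge to minimizing textures. This derives the classical theory of the Skyrme crystal from the many-body Hamiltonian. In particular, without Zeeman coupling an arbitrarily small doping removes a fixed fraction of the spin polarization.

## 1. Introduction

Electrons in the lowest Landau level form a ferromagnet at filling factor one. Sondhi, Karlhede, Kivelson and Rezayi [17] predicted that, for weak Zeeman coupling, added charges enter as skyrmions. These are slowly varying spin textures whose topological density equals their charge density (see also [14]). The resulting rapid loss of polarization away from filling one was observed in [1].

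At positive skyrmion density, the ground state is expected to be a classical texture, called the Skyrme crystal. Brey, Fertig, Côté and MacDonald [4] obtained it in Hartree–Fock theory. In the sigma model, all holomorphic textures of a given degree have the same gradient energy [2], and the Coulomb and Zeeman energies should select among them. Green, Kogan and Tsvelik [7] used elliptic functions for this purpose. Kovrizhin, Douçot and Moessner [10] developed a multicomponent theory, supporting the restriction to holomorphic textures by a conjectured gap in the Hessian of the gradient energy.

These works start from an approximation to the many-body problem. Exact results are available for contact interactions. MacDonald, Fertig and Brey [12] found their zero-energy states, and Pasquier [15] treated a particle-hole symmetric version whose ground state energy equals the charge. For the Coulomb interaction, certified numerical lower bounds at fractional fillings were obtained recently in [6]. We are not aware of a previous derivation of the classical theory at positive skyrmion density.

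Here we give such a derivation, for the unscreened Coulomb interaction and without any ansatz for the state. The difficulty is that the energy which selects the texture is smaller than the leading term by a factor $|\delta|^{1/2}$. We therefore need a lower bound that is sharp at leading order and whose remainder forces the state to be classical and holomorphic. We obtain it by expanding the interaction in integer-valued charges of discs. We do not prove that the classical minimizers are periodic.

## 2. Model and Main Results

### 2.1. The Model

We identify the plane with $\mathbb C$. Lengths are measured in units of $\sqrt2\,\ell_B$ and energies in units of $e^2/(\sqrt2\,\epsilon\ell_B)$, where $\ell_B$ is the magnetic length. **Planar integrals are taken with respect to Lebesgue measure divided by $\pi$**, which counts flux quanta.

The lowest Landau level $\mathfrak h$ has the orthonormal basis $\varphi_m(z)=z^me^{-|z|^2/2}/\sqrt{m!}$, $m\ge0$. Let $e_z\in\mathfrak h$ be the unit vector with $\langle e_z,\varphi\rangle=\varphi(z)$, so that $|\langle e_z,e_{z'}\rangle|=e^{-|z-z'|^2/2}$. Put
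$$\Pi_z=|e_z\rangle\langle e_z|,\qquad T_f=\int f(z)\Pi_z\,dz .$$
Then $T_1=1$, $\|T_f\|\le\|f\|_\infty$ and $\|T_f\|_1\le\|f\|_1$.

The observables form the CAR algebra over $\mathfrak h\otimes\mathbb C^2$ (see [3]). It contains the second quantization $d\Gamma(B)$ of every trace class operator $B$, and $\|d\Gamma(B)\|\le\|B\|_1$. The hole density and the spin density are
$$k(z)=1-d\Gamma(\Pi_z\otimes1),\qquad s(z)=d\Gamma(\Pi_z\otimes\sigma),$$
where $\sigma$ is the vector of Pauli matrices.

We call a state $\omega$ *homogeneous* if it is invariant under magnetic translations. Crystalline states are included, after averaging over their position. The doping of $\omega$ is $\delta=\omega(k(0))$, and its magnetization is $M(\omega)=\omega(s_3(0))$. By Bochner's theorem,
$$\omega(k(z)k(0))-\delta^2=\int e^{i\xi\cdot z}\,d\mu_\omega(\xi)$$
for a positive measure $\mu_\omega$. All its moments are finite, since $k$ is smooth in norm. We abbreviate $x=|\xi|^2/4$, so that $x^{-1/2}$ is the Fourier transform of $|z|^{-1}$, and define
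$$H(\omega)=\frac12\int x^{-1/2}\,d\mu_\omega\in[0,\infty].\tag{2.1}$$

The truncated pair density of $\omega$ is $\omega(k(z)k(0))-\delta^2-(1-\delta)e^{-|z|^2}$. Hence the Coulomb energy per flux quantum, with a neutralizing background, is $H(\omega)-\frac{\sqrt\pi}2(1-\delta)$. If the pair density decays slowly, one inserts a factor $e^{-\varepsilon|z|}$ and lets $\varepsilon\to0$. We drop the explicit term, which is affine in $\delta$, and define the ground state energy by the infinite-volume variational principle
$$e(\delta,g)=\inf\{H(\omega)+g(1-M(\omega)):\ \omega\text{ homogeneous with doping }\delta\}.$$
Here $2g\ge0$ is the Zeeman splitting. The infimum is attained, because $H$ is weak-$*$ lower semicontinuous. We call the minimizers ground states.

*Remark.* The antilinear particle-hole transformation reverses the signs of $k$ and $s$. Composing it with a spin rotation gives $e(-\delta,g)=e(\delta,g)$. All proofs are therefore written for $\delta>0$.

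### 2.2. The Classical Functional

A holomorphic map $w:\mathbb C\to\mathbb C\cup\{\infty\}$ has the spin field and topological density
$$n=\frac{(2\operatorname{Re}w,\,2\operatorname{Im}w,\,1-|w|^2)}{1+|w|^2},\qquad \rho=\frac{|w'|^2}{(1+|w|^2)^2}=\frac18|\nabla n|^2 .$$
A *texture* is a random holomorphic map with translation invariant law and $\mathbb E\rho=1$. For example, one can translate an elliptic function of the appropriate density by a uniformly distributed vector.

For a real stationary random field $u$, let $\nu_u$ be the spectral measure of $u-\mathbb Eu$. Its Coulomb seminorm is
$$\|u\|_{\rm C}^2=\int x^{-1/2}\,d\nu_u=\sup_f\operatorname{Var}\int fu .\tag{2.2}$$
The supremum is over real radial Schwartz functions with $|\hat f|^2\le x^{-1/2}$. It makes sense for every integrable stationary field. If it is finite and $u\ge0$, then taking a Gaussian $f$ shows that the local masses of $u$ have second moments, so that $\nu_u$ exists.

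For $b\ge0$ we define
$$c(b)=\inf_{\text{textures}}\Big\{\frac12\|\rho\|_{\rm C}^2+b\,(1-\mathbb En_3)\Big\}.\tag{2.3}$$

### 2.3. Main Results

**Theorem 2.1.** *Let $\delta\to0$ and $g/|\delta|^{3/2}\to b\in[0,\infty)$, with $g\geq0$. Then*
$$e(\delta,g)=\frac{\sqrt\pi}4|\delta|+c(b)\,|\delta|^{3/2}+o(|\delta|^{3/2}).$$
*The infimum in (2.3) is attained, and $c(b)\ge c(0)>0$.*

In conventional units the first coefficient is $\frac14\sqrt{\pi/2}\,e^2/(\epsilon\ell_B)$, the skyrmion energy predicted in [17]. The second term has the opposite sign to the Madelung energy of a Wigner crystal of point charges.

To describe the ground states, put $L=\delta^{-1/2}$ and
$$S(f)=\int f(y)\,s(Ly)\,dy,\qquad f\in L^1(\mathbb C).$$

**Theorem 2.2.** *In the limit of Theorem 2.1, with $\delta>0$, let $\omega_\delta$ be homogeneous states with doping $\delta$ and energy $e(\delta,g)+o(\delta^{3/2})$. Every sequence $\delta\to0$ has a subsequence along which*
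$$\omega_\delta\big(S_{i_1}(f_1)\cdots S_{i_l}(f_l)\big)\to\mathbb E\prod_{j=1}^l\int f_j\,n_{i_j}$$
*for all $l$, $i_j$ and $f_j\in L^1$, where $n$ is a minimizing texture for (2.3). Every limit point $M_*$ of $M(\omega_\delta)$ satisfies*
$$1-M_*\ge c'(b+)>0,\qquad\text{and}\qquad 1-M_*\le c'(b-)\ \text{ if }b>0 .\tag{2.4}$$

The function $c$ is concave and $c(b)/b\to0$ as $b\to\infty$. Thus the magnetization converges to $1-c'(b)$ for all but countably many $b$, and this limit tends to one as $b\to\infty$. Depolarization therefore takes place on the scale $|\delta|\sim g^{2/3}$.

For $g=0$, the fully polarized state is a ground state at $\delta=0$. By (2.4) and spin rotation invariance, the magnetization vector of every ground state at small $\delta\ne0$ has length at most $1-c'(0+)+o(1)$.

### 2.4. Outline of the Proof

Section 3 shows that textures of finite energy have an integrable amount of regularity, and establishes the properties of $c(b)$. In Section 4 we turn a texture into a quasi-free state and obtain the upper bound.

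Section 5 contains the many-body inequality behind the lower bound. Its remainder says that the charge of a disc is usually $0$ or $1$, and that two consecutive discs are rarely both charged. In Section 6 we deduce from this that the macroscopic spin field is holomorphic and that its topological density fluctuates no more than the charge does. Section 7 completes the proof.

The notation $A\lesssim B$ means $A\le CB$ with $C$ independent of $\delta$. For matrices, $|\cdot|$ is the Hilbert–Schmidt norm. Averages over an angle $\theta$ are written $\langle\cdot\rangle_\theta$.

## 3. The Classical Problem

For a holomorphic map, define the regularity radius
$$r(y)=\sup\Big\{t\le1:\ \int_{B(y,t)}\rho\le\tfrac12\Big\}.$$
This function is positive and 1-Lipschitz.

**Lemma 3.1.** *We have $\rho\le r^{-2}$, and $|\nabla^jn|\le C_j\,r(y)^{-j}$ on $B(y,r(y)/4)$. For a texture,*
$$\mathbb E\,r^{-3}\lesssim1+\|\rho\|_{\rm C}^2 .\tag{3.1}$$

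*Proof.* Dufresnoy's inequality [9, Thm. 6.1] states that $\rho(y)\le t^{-2}A/(1-A)$ whenever $A=\int_{B(y,t)}\rho<1$. This gives $\rho\le r^{-2}$, and hence $\rho\le4r(y)^{-2}$ on $B(y,r(y)/2)$. Rotate the target so that $w(y)=0$. Then $\arctan|w|\le1$ on this ball, and Cauchy's estimates give the bounds on the derivatives.

By the definition of $r$,
$$r(0)^{-3}\le1+12\int_0^1t^{-4}\Big(\int_{B(0,t)}\rho\Big)^2dt .$$
The inner integral has mean $t^2$. Its variance is integrated using
$$\int_0^\infty t^{-4}\,|\hat1_{B(0,t)}(\xi)|^2\,dt=\text{const}\cdot|\xi|^{-1},$$
which proves (3.1). ∎

**Proposition 3.2.** *The infimum $c(b)$ is finite, attained and positive. It is concave and strictly increasing in $b$, and $c(b)/b\to0$ as $b\to\infty$.*

*Proof.* Let $\wp$ be the Weierstrass function of a lattice whose cell has measure 2. Random translates of $\varepsilon\wp$ are textures of finite energy, and $\mathbb En_3\to1$ as $\varepsilon\to0$. Hence $c(b)<\infty$ and $c(b)/b\to0$.

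Consider a minimizing sequence. Since $r$ is 1-Lipschitz, $r(y)^{-1}\le8\int_{B(y,1)}r^{-3}$. By Lemma 3.1, the supremum of $\rho$ over any bounded set is then bounded in probability. The laws are therefore tight for locally uniform convergence. A limit is stationary and holomorphic. It satisfies $\mathbb E\rho=1$, because $\mathbb E\rho^{3/2}$ is bounded along the sequence. By Fatou's lemma and (2.2), it is a minimizer.

If $c(0)=0$, a minimizer has $\rho\equiv1$. This contradicts Liouville's equation $\Delta\log\rho=-8\rho$, which holds wherever $\rho>0$. Concavity is clear from (2.3). Finally, every texture has $\mathbb En_3<1$, so testing $c(b)$ with a minimizer for $b'>b$ gives $c(b)<c(b')$. ∎

## 4. Proof of Theorem 2.1: Upper Bound

Fix a minimizing texture, and set
$$p(z)=\tfrac12\big(1+n(z/L)\cdot\sigma\big),\qquad\rho_L(z)=\delta\rho(z/L),\qquad R=Lr(0).$$
Errors will be measured by $\mathcal R=\min\{R^{-2},R^{-4}\}$. By (3.1) and dominated convergence,
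$$\mathbb E\mathcal R=L^{-3}\,\mathbb E\big[r(0)^{-3}\min\{R,R^{-1}\}\big]=o(\delta^{3/2}).\tag{4.1}$$

For an operator $0\le\gamma\le1$ on $\mathfrak h\otimes\mathbb C^2$, with matrix kernel $\gamma(z,z')=\langle e_z,\gamma e_{z'}\rangle$, let
$$k_\gamma(z)=1-\operatorname{tr}\gamma(z,z),\qquad X_\gamma=\operatorname{Re}\int\frac{\operatorname{tr}[\gamma(0,z)(1-\gamma)(z,0)]}{|z|}\,dz .$$
Our operators $\gamma$ will depend covariantly on the texture and obey $|\gamma(z,z')|\lesssim e^{-c|z-z'|^2}$. The average $\omega_\gamma$ of the corresponding quasi-free states is homogeneous. It has doping $\mathbb Ek_\gamma$, and Wick's rule gives
$$H(\omega_\gamma)=\tfrac12\|k_\gamma\|_{\rm C}^2+\tfrac12\mathbb EX_\gamma .\tag{4.2}$$

### 4.1. The Exchange Energy

Let $T=\int\Pi_z\otimes p(z)\,dz$ and
$$\gamma=3T^2-2T^3=T-(2T-1)(T^2-T).$$
This is McWeeny's purification [13]. Since $0\le T\le1$, we have $0\le\gamma\le1$.

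**Lemma 4.1.** *We have $|k_\gamma(0)-\rho_L(0)|+|X_\gamma-\frac{\sqrt\pi}2\rho_L(0)|\lesssim\mathcal R$.*

*Proof.* For $R\le1$ this holds because $k_\gamma$ and $X_\gamma$ are bounded and $\rho_L(0)\le R^{-2}$. Let $R>1$. By Lemma 3.1, the Taylor term of $p$ of degree $j\le3$ at the origin is $O((|z|/R)^j)$. The remainder is $O((|z|/R)^4)$ for all $z$; for $|z|>R/4$ this follows from the boundedness of $p$.

Both $k_\gamma(0)$ and $X_\gamma$ are finite sums of multilinear integrals of $p$, with kernels that have Gaussian decay in all variables. We may therefore expand them through third order, with error $O(R^{-4})$. The odd orders vanish, since both quantities are invariant under $p(z)\mapsto p(-z)$.

After a spin rotation, $w(z/L)=\beta z+\beta'z^2+\dots$, where $|\beta|^2=\rho_L(0)$. Let $a^\dagger=T_z$, so that $T_{|z|^2}=aa^\dagger$ and $[a,a^\dagger]=1$. With $B=\beta a^\dagger+\beta'a^{\dagger2}$ we have, through second order,
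$$T=\begin{pmatrix}1-|\beta|^2aa^\dagger&B^\dagger\\B&|\beta|^2aa^\dagger\end{pmatrix},\qquad T^2-T=\begin{pmatrix}0&0\\0&-|\beta|^2\end{pmatrix}.$$
To this order, $\gamma$ differs from $T$ only in its lower right entry, which becomes $|\beta|^2a^\dagger a$. Hence
$$\gamma(z,0)=e^{-|z|^2/2}\begin{pmatrix}1-|\beta|^2&0\\\beta z+\beta'z^2&0\end{pmatrix}.$$
Through second order this gives $k_\gamma(0)=|\beta|^2$ and
$$X_\gamma=|\beta|^2\int\frac{(1-|z|^2)e^{-|z|^2}}{|z|}\,dz=\frac{\sqrt\pi}2|\beta|^2 .\qquad∎$$

### 4.2. The Direct Energy

The difference $k_\gamma-\rho_L$ is small in mean, but this does not control its long-range Coulomb energy. We will correct the density. First we replace $\rho_L$ by a density that the Landau level can accommodate, using a version of the divisible sandpile [11].

**Lemma 4.2.** *For $\delta<\frac12$ there is a field $u$, depending covariantly on the texture, with $0\le u\le\frac12$, $\mathbb Eu=\delta$ and*
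$$\|u\|_{\rm C}^2\le\delta^{3/2}\big(\|\rho\|_{\rm C}^2+o(1)\big),\qquad\mathbb E|u-\rho_L|=o(\delta^{3/2}).$$

*Proof.* Let $u_0=e^{-|\cdot|^2}*\rho_L$. By Lemma 3.1, $\mathbb E|\nabla\rho|\lesssim\mathbb Er^{-3}<\infty$. Hence $\mathbb E|\rho(y)-\rho(0)-y\cdot\nabla\rho(0)|$ is $O(|y|)$ for all $y$ and $o(|y|)$ as $y\to0$. Since the Gaussian is even, $\mathbb E|u_0-\rho_L|=o(\delta/L)$.

Put $J(u)=\int(1+x^{-1/2})\,d\nu_u$. By dominated convergence,
$$J(u_0)=\delta^{3/2}\int(1+\sqrt{\delta x})\,e^{-2\delta x}x^{-1/2}\,d\nu_\rho=\delta^{3/2}\big(\|\rho\|_{\rm C}^2+o(1)\big).$$

Let $P$ be the Fourier multiplier $(1+\sqrt x)^{-1}$. It is convolution with a probability density, namely a mixture of Poisson kernels, and $(1-P)^{-1}$ has symbol $1+x^{-1/2}$. Define
$$v_j=(u_j-\tfrac12)_+,\qquad u_{j+1}=u_j-(1-P)v_j .$$
Then $\mathbb Eu_j=\delta$ and $u_j\ge\min\{u_0,\frac12\}$. As $\nu_{u_j}$ has no atom at the origin,
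$$J(u_{j+1})=J(u_j)-2\,\mathbb E[(u_j-\delta)v_j]+\mathbb E[v_j(1-P)v_j]\le J(u_j)-(1-2\delta)\,\mathbb Ev_j .$$
Thus $\sum_j\mathbb Ev_j<\infty$, and $u_j$ converges in mean to a field $u\le\frac12$. By lower semicontinuity, $\|u\|_{\rm C}^2\le J(u_0)$. Finally,
$$\mathbb E|u-u_0|=2\,\mathbb E(u_0-u)_+\le2\,\mathbb E(u_0-\tfrac12)_+\le2\,\mathbb E|u_0-\rho_L|+4\,\mathbb E\mathcal R ,$$
where we used $(\rho_L(0)-\frac12)_+\le2\mathcal R$. Now apply (4.1). ∎

By (4.1) and the two lemmas, $\mathbb E|u-k_\gamma|=o(\delta^{3/2})$. Define
$$a_+(z)=\frac{(u-k_\gamma)_+(z)}{\operatorname{tr}\gamma^2(z,z)},\qquad a_-(z)=\frac{(k_\gamma-u)_+(z)}{\operatorname{tr}(1-\gamma)^2(z,z)},$$
with $0/0=0$. The denominators are at least $\frac12(1-k_\gamma)^2$ and $\frac12(1+k_\gamma)^2$, respectively. Since $0\le u\le\frac12$, it follows that $a_\pm\le\min\{1,8|u-k_\gamma|\}$. Therefore
$$\gamma'=\gamma-\gamma T_{a_+}\gamma+(1-\gamma)T_{a_-}(1-\gamma)$$
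satisfies $0\le\gamma'\le1$. The Gaussian bounds on the kernels give
$$\mathbb E|X_{\gamma'}-X_\gamma|\lesssim\mathbb E|u-k_\gamma|=o(\delta^{3/2}).$$

To compute the new density, let
$$j_v(z)=a_+(z)\,|\gamma(z+v,z)|^2-a_-(z)\,|(1-\gamma)(z+v,z)|^2 .$$
Then $\int j_v\,dv=u-k_\gamma$, and so
$$k_{\gamma'}(z)=u(z)+\int\big(j_v(z-v)-j_v(z)\big)\,dv .$$
Each $j_v$ is stationary, so $\mathbb Ek_{\gamma'}=\delta$ exactly. From $|e^{i\xi\cdot v}-1|^2\le2|\xi||v|$ we get
$$\|j_v(\cdot-v)-j_v\|_{\rm C}^2\le4|v|\,\mathbb Ej_v^2\lesssim|v|e^{-c|v|^2}\,\mathbb E|u-k_\gamma| .$$
Hence $\|k_{\gamma'}-u\|_{\rm C}=o(\delta^{3/4})$. Inserting these estimates in (4.2) yields
$$H(\omega_{\gamma'})\le\frac{\sqrt\pi}4\delta+\frac12\delta^{3/2}\|\rho\|_{\rm C}^2+o(\delta^{3/2}).$$
Moreover $\mathbb E|\gamma'(0,0)-p(0)|\to0$, so $M(\omega_{\gamma'})\to\mathbb En_3$. This proves the upper bound. ∎

## 5. A Many-Body Bogomolny Inequality

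Define the hole charges of an orbital and of a disc by
$$k_m=1-d\Gamma(|\varphi_m\rangle\langle\varphi_m|\otimes1),\qquad h_m=k_0+\dots+k_m .$$
These operators commute, and $k_m$ takes the values $0,\pm1$. Thus $h_m$ and $h_{m+1}$ are integers differing by at most one, and both terms of
$$d_m=h_m(h_m-1)+h_mh_{m+1}$$
are non-negative. Here it matters that there are exactly two spin states. We set $h_{-1}=d_{-1}=0$.

**Proposition 5.1.** *Let $\omega$ be homogeneous with doping $0<\delta<1$, and let $\mathcal E=2H(\omega)-\frac{\sqrt\pi}2\delta$. For all $\kappa>0$,*
$$\int\big(x^{-1/2}-(x+\kappa)^{-1/2}\big)\,d\mu_\omega\le\mathcal E+\kappa\delta+\delta^2\kappa^{-1/2}.\tag{5.1}$$
*Moreover,*
$$\sum_{m+1\le1/\delta}(m+1)^{-5/2}\,\omega(d_m)\lesssim\mathcal E+2\delta^{3/2}.\tag{5.2}$$

For the contact interaction of [15], the single inequality $h_0^2\ge h_0$ gives the sharp linear bound. Our use of discs of all sizes is related to the Fefferman–de la Llave decomposition [5], but we also need the products $h_mh_{m+1}$.

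Differentiating $e^{|z|^2}\Pi_z=\sum_{j,l}\bar z^jz^l|\varphi_j\rangle\langle\varphi_l|/\sqrt{j!\,l!}$ at the origin gives
$$k_m=\big(L_m(-\partial\bar\partial)k\big)(0),\qquad d\Gamma(|\varphi_0\rangle\langle\varphi_j|\otimes1)=-\frac{\partial^jk(0)}{\sqrt{j!}}\quad(j\ge1),\tag{5.3}$$
where $L_m$ is the Laguerre polynomial. The symbol of $-\partial\bar\partial$ is $x$. With $\ell_m=L_0+\dots+L_m=L_m^{(1)}$, we obtain
$$\omega(h_mh_l)=\int\ell_m(x)\ell_l(x)\,d\mu_\omega+\delta^2\ell_m(0)\ell_l(0),\qquad\omega(h_m)=(m+1)\delta .\tag{5.4}$$

For $\lambda>0$ and $m\ge-1$, let
$$q_m=\int_0^\infty e^{-t}\Big(\frac t{t+\lambda}\Big)^{m+1}dt .$$
This sequence decreases from $q_{-1}=1$ to zero. Therefore, for $m\ge0$, the numbers
$$\alpha_m=\frac{q_m(q_{m-1}-q_{m+1})}{m+1},\qquad\beta_m=\frac{q_m^2}{m+1}-\frac{q_{m+1}^2}{m+2}$$
are positive, and $\sum_m(m+1)\alpha_m=q_0$ by telescoping.

**Lemma 5.2.** *For $x\ge0$ and $N\ge0$,*
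$$\frac1{x+\lambda}\ge\sum_{m=0}^N\big(\alpha_m\ell_m^2+\beta_m\ell_m\ell_{m+1}\big)+\frac{q_{N+1}^2}{N+2}\,\ell_N\ell_{N+1}.$$

*Proof.* The Laplace transform $\int_0^\infty xe^{-(1+t)x}\ell_m\,dx=(m+1)t^m(1+t)^{-m-2}$ and an integration by parts show that
$$q_m=\int_0^\infty\frac{xe^{-x}\ell_m(x)}{x+\lambda}\,dx\qquad(m\ge0).\tag{5.5}$$
The polynomials $\ell_m$ are orthogonal for the weight $xe^{-x}$. Their recurrence, with $\ell_{-1}=0$, and (5.5) give
$$\ell_{m+1}+\ell_{m-1}=\Big(2-\frac x{m+1}\Big)\ell_m,\qquad q_{m+1}+q_{m-1}=\Big(2+\frac\lambda{m+1}\Big)q_m .$$
As in the Christoffel–Darboux formula, let $W_m=q_m\ell_{m+1}-q_{m+1}\ell_m$. Then $W_{-1}=1$ and $W_{m-1}-W_m=(x+\lambda)q_m\ell_m/(m+1)$. Multiplying by $W_{m-1}+W_m$, we find
$$\frac{W_{m-1}^2-W_m^2}{x+\lambda}=\alpha_m\ell_m^2+\frac{q_m^2}{m+1}\big(\ell_m\ell_{m+1}-\ell_{m-1}\ell_m\big).$$
Sum over $0\le m\le N$ and use $W_N^2\ge0$. ∎

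*Proof of Proposition 5.1.* Integrate the inequality of the lemma against $\mu_\omega$ plus a mass $\delta^2$ at the origin, and use (5.4). The last term contributes a multiple of $\omega(h_Nh_{N+1})\ge0$, which we drop. Letting $N\to\infty$ gives
$$\int\frac{d\mu_\omega}{x+\lambda}+\frac{\delta^2}\lambda\ge\delta q_0+\sum_m\min\{\alpha_m,\beta_m\}\,\omega(d_m).$$

Next we use $(x+\kappa)^{-1/2}=\pi^{-1}\int_\kappa^\infty(\lambda-\kappa)^{-1/2}(x+\lambda)^{-1}d\lambda$. By (5.5), this integration turns $q_0$ into
$$\int_0^\infty\frac{xe^{-x}}{\sqrt{x+\kappa}}\,dx\ge\frac{\sqrt\pi}2-\kappa .$$
Consequently,
$$\int\big(x^{-1/2}-(x+\kappa)^{-1/2}\big)\,d\mu_\omega+\sum_m\frac{\omega(d_m)}\pi\int_\kappa^\infty\frac{\min\{\alpha_m,\beta_m\}}{\sqrt{\lambda-\kappa}}\,d\lambda\le\mathcal E+\kappa\delta+\frac{\delta^2}{\sqrt\kappa}.$$
This contains (5.1).

For (5.2), take $\kappa=\delta$ and retain only the range $2\le(m+1)\lambda\le3$. Restricting the integrals for $q_m$ and $q_m-q_{m+1}$ to $1\le t\le2$ shows that $q_m\gtrsim1$ and $q_m-q_{m+1}\gtrsim(m+1)^{-1}$ in this range. Hence $\alpha_m,\beta_m\gtrsim(m+1)^{-2}$, and (5.2) follows. ∎

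## 6. The Classical Limit

In this section $\omega=\omega_\delta$ is a sequence of homogeneous states with $\delta\to0$ and
$$H(\omega)\le\frac{\sqrt\pi}4\delta+C\delta^{3/2}.\tag{6.1}$$
Implicit constants may depend on $C$. By (5.2),
$$\sum_{m+1\le1/\delta}(m+1)^{-5/2}\,\omega(d_m)\lesssim\delta^{3/2}.\tag{6.2}$$
In particular $\omega(k_0^2)\le\delta+\omega(d_0)\to0$. The macroscopic charge is
$$Q(f)=\int f(z/L)\,k(z)\,dz,\qquad\text{with}\quad\omega(Q(f))=\int f .$$

**Proposition 6.1.** *Along a subsequence, the moments of $S$ converge to those of a texture $n$. For every real radial Schwartz function $f$,*
$$\operatorname{Var}\int f\rho\le\liminf_{\delta\to0}\ \omega\Big(\big(Q(f)-\textstyle\int f\big)^2\Big).\tag{6.3}$$

### 6.1. The Spin Field

Let $\mathcal K$ be the unit ball of $L^\infty(\mathbb C;\mathbb R^3)$ with the weak-$*$ topology. A *polynomial* $\Phi$ on $\mathcal K$ is a polynomial in finitely many variables $\int fn_i$ with $f\in L^1$. Substituting $S_i(f)$ for these variables, in some fixed order, gives an operator $\Phi_\delta$.

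Since $S_i(f)=\delta\,d\Gamma(T_{f(\cdot/L)}\otimes\sigma_i)$, we have $\|[S_i(f),S_j(f')]\|\lesssim\delta\|f\|_\infty\|f'\|_1$. Also $\|v\cdot S(f)\|\le\|f\|_1$ for unit vectors $v$. The sequences $S_i(f)$, taken modulo null sequences, thus generate a commutative $C^*$-algebra whose characters are points of $\mathcal K$. It follows that
$$\limsup_{\delta\to0}\|\Phi_\delta\|\le\|\Phi\|_\infty .$$
After passing to a subsequence, $\omega(\Phi_\delta)\to\mathbb E\Phi$ for all polynomials, where $\mathbb E$ refers to a stationary random element $n$ of $\mathcal K$. Pointwise values of $n$ are understood as Lebesgue values. By stationarity they exist almost surely at any given point.

**Lemma 6.2.** *Almost surely $|n|=1$ and $n\in H^1_{\rm loc}$. Moreover $\mathbb E|\nabla n|^2<\infty$.*

*Proof.* Let $s^{(j)}=d\Gamma(|\varphi_j\rangle\langle\varphi_j|\otimes\sigma)$ and $E_j=d\Gamma(|\varphi_0\rangle\langle\varphi_j|\otimes1)$. For $j\ge1$, the completeness relation of the Pauli matrices gives
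$$s^{(j)}\cdot s^{(0)}=(1-k_0)(1+k_j)-2E_jE_j^\dagger .$$
By (5.3), therefore,
$$1-\omega(s^{(j)}\cdot s^{(0)})\le\omega(k_0^2)^{1/2}+2\int\frac{x^j}{j!}\,d\mu_\omega .$$
Fix $0<t<1$, and let $\eta_t(y)=t^{-2}e^{-|y|^2/t^2}$ and $N=1+t^2/\delta$. Then $S(\eta_t)=N^{-1}\sum_j(1-1/N)^js^{(j)}$, so that
$$1-\omega\big(S(\eta_t)\cdot s(0)\big)\le\frac2N\int e^{x-x/N}\,d\mu_\omega+o(1).\tag{6.4}$$

The Hille–Hardy formula [18, §5.1] states that, for $0<\zeta<1$,
$$(1-\zeta)\sum_m\zeta^mL_m(x)^2=\exp\Big(-\frac{2x\zeta}{1-\zeta}\Big)\,I_0\Big(\frac{2x\sqrt\zeta}{1-\zeta}\Big).$$
Take $\sqrt\zeta=(2N-1)/(2N+1)$. Since $I_0(v)\gtrsim e^v/\sqrt{1+v}$, the right side is
$$\gtrsim\frac{e^{x-x/(2N)}}{\sqrt{1+Nx}}\ge\frac{e^{x-x/N}}N .$$
By (5.3), the integral term in (6.4) is thus bounded by a constant times $N^{-1}\sum_me^{-2m/N}\omega(k_m^2)$.

For $m+1\le1/\delta$ we use $k_m^2\le h_m^2+h_{m-1}^2$, which gives $\omega(k_m^2)\le2(m+1)\delta+\omega(d_m+d_{m-1})$. For larger $m$ we use $k_m^2\le1\le(m+1)\delta$. By (6.2), the resulting bound is $O(N\delta+(N\delta)^{3/2})$.

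The bounded functions $\omega(s(Ly)\cdot s(0))$ converge weak-$*$ to $\mathbb E\,n(y)\cdot n(0)$, as one sees by testing against convolutions. Let $\nu$ be the spectral measure of this limit. Its total mass is $\mathbb E|n|^2\le1$, and we have shown that
$$1-\int e^{-t^2x}\,d\nu\lesssim t^2 .$$
Letting $t\to0$ gives $\mathbb E|n|^2=1$ and $\int x\,d\nu<\infty$. ∎

### 6.2. The State Near the Boundary of a Disc

From now on $p=\frac12(1+n\cdot\sigma)$. For $\tau>0$, define an operator $G$ on $\ell^2(\mathbb Z)\otimes\mathbb C^2$ by
$$G_{jl}=\big\langle p(\sqrt\tau e^{i\theta})\,e^{i(l-j)\theta}\big\rangle_\theta .$$
By Lemma 6.2 it is a projection for almost every $(n,\tau)$. Consider the two observables
$$\chi^{(1)}_m=1\{k_m=1\},\qquad\chi_m^{(2)}=1\{k_m=1,\ k_{m+1}=-1\}.$$
Let $\chi^{(1)}(\tau)$ and $\chi^{(2)}(\tau)$ be the probabilities of the corresponding events at sites $0,1$ in the quasi-free state with density matrix $G$. The next lemma is a local equilibrium statement in the spirit of [8].

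**Lemma 6.3.** *For every polynomial $\Phi$, every $F\in C_c(0,\infty)$ and $i=1,2$,*
$$\delta\sum_mF(\delta m)\,\omega(\Phi_\delta\chi_m^{(i)})\to\mathbb E\Big[\Phi\int_0^\infty F(\tau)\chi^{(i)}(\tau)\,d\tau\Big].\tag{6.5}$$
*Let $\rho^+=|(\partial p)p|^2$ and $\rho^-=|(\bar\partial p)p|^2$. Then, as $\tau\to0$,*
$$\chi^{(1)}(\tau)/\tau\to\rho^+(0)+\rho^-(0),\qquad\chi^{(2)}(\tau)/\tau\to\rho^+(0)\qquad\text{in mean}.\tag{6.6}$$

*Proof. Step 1.* Let $X$ be a polynomial in the creation and annihilation operators over $\ell^2(\mathbb Z)\otimes\mathbb C^2$. For large $m$, define $X_m$ by identifying site $j$ with $\varphi_{m+j}$. The commutator of $S_i(f)$ with a normalized annihilation operator has norm at most $\delta\|f\|_\infty$. Hence $[\Phi_\delta,X_m]\to0$ uniformly in $m$, and every subsequential limit of
$$\Phi\otimes F\otimes X\mapsto\delta\sum_mF(\delta m)\,\omega(\Phi_\delta X_m)$$
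is a positive functional. For $X=1$ it equals $\mathbb E\Phi\int F$. By the Radon–Nikodym theorem and separability, it has the form $\mathbb E[\Phi\int F(\tau)\omega_{n,\tau}(X)\,d\tau]$ with states $\omega_{n,\tau}$.

To identify these states, take
$$f(y)=F(|y|^2)\,e^{ij\arg y},\qquad F\in C_c(0,\infty),\ j\in\mathbb Z.\tag{6.7}$$
Then $T_{f(\cdot/L)}$ is the weighted shift $\varphi_m\mapsto t_m\varphi_{m+j}$, where $t_m=0$ for $m+j<0$ and otherwise
$$t_m=\frac1{\sqrt{m!\,(m+j)!}}\int_0^\infty F(\delta v)\,v^{m+j/2}e^{-v}\,dv .$$
Concentration of the Gamma distribution gives $\delta\sum_m|t_m-F(\delta m)|\to0$.

Up to an error vanishing in norm, the averaged one-body operators are therefore linear combinations of the $S_i(f)$ and of $\int f(y)(1-k(Ly))\,dy$. In the latter, $k$ can be dropped because $\omega(k_0^2)\to0$. Hence $\omega_{n,\tau}$ has the one-body density matrix $G$. A state whose one-body density matrix is a projection is the corresponding quasi-free state. This proves (6.5).

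*Step 2.* The spectral representation and Lemma 6.2 give
$$\mathbb E|n(y)-n(0)-y\cdot\nabla n(0)|^2=o(|y|^2).\tag{6.8}$$
Choose the spin basis so that $n(0)=(0,0,1)$, and let $v=(n_1+in_2)/2$. At the origin, $\rho^+=|\partial v|^2$, $\rho^-=|\bar\partial v|^2$ and $\rho^++\rho^-=\frac18|\nabla n|^2$. With averages over the circle of radius $\sqrt\tau$,
$$\chi^{(1)}(\tau)=\det(1-G_{00})=\tfrac14\big\langle|n-\langle n\rangle_\theta|^2\big\rangle_\theta .$$
The first limit in (6.6) now follows from (6.8).

Next, $\chi^{(2)}(\tau)$ is the determinant of the restriction of $G-1_{\{0\}}$ to the sites $0,1$. Let $\varepsilon^2=\langle|n-n(0)|^2\rangle_\theta$, and note that $p_{\downarrow\downarrow}=\frac14|n-n(0)|^2$. Up to $O(\varepsilon^2)$, the diagonal entries at $0{\uparrow},0{\downarrow},1{\uparrow},1{\downarrow}$ are $0,-1,1,0$. All off-diagonal entries are $O(\varepsilon)$. Only the transposition of $0{\uparrow}$ and $1{\downarrow}$ contributes at order $\varepsilon^2$, so
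$$\chi^{(2)}(\tau)=|\langle ve^{-i\theta}\rangle_\theta|^2+O(\varepsilon^3).$$
By (6.8), the first term divided by $\tau$ tends to $|\partial v(0)|^2$ in mean. Also $\varepsilon^2/\tau$ converges in mean, while $\varepsilon\le2$ tends to zero in probability. Hence $\mathbb E\varepsilon^3=o(\tau)$. ∎

### 6.3. Charge and Topological Density

Fix a smooth non-increasing function $\psi\ge0$ on $[0,\infty)$ that is constant near zero, is supported in $[0,1]$, and has integral one. For $0<t<\frac12$ let
$$f_t(y)=t^{-2}\psi(|y|^2/t^2),\qquad F_t(\tau)=-t^{-4}\psi'(\tau/t^2),\qquad\rho_t^{(i)}=\int_0^\infty F_t(\tau)\chi^{(i)}(\tau)\,d\tau .$$
Then $\int f_t=\int_0^\infty\tau F_t(\tau)\,d\tau=1$. As $t\to0$, the variables $\rho_t^{(i)}$ thus converge in mean to the limits in (6.6).

**Lemma 6.4.** *For every polynomial $\Phi$ and $i=1,2$,*
$$\limsup_{\delta\to0}\big|\omega(\Phi_\delta Q(f_t))-\mathbb E[\Phi\rho_t^{(i)}]\big|\lesssim t\,\|\Phi\|_\infty .$$

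*Proof.* The operator $T_{f_t(\cdot/L)}$ is diagonal in the basis $\varphi_m$. Summation by parts gives
$$Q(f_t)=\sum_ma_mh_m,\qquad a_m=\delta\int_0^\infty F_t(\delta v)\,\frac{v^{m+1}e^{-v}}{(m+1)!}\,dv .$$
We have $0\le a_m\lesssim\delta t^{-4}$. For fixed $t$, concentration of the Gamma distribution gives $\sum_m|a_m-\delta F_t(\delta m)|\to0$ and $\sum_{m>2t^2/\delta}m^2a_m\to0$. Let $D_m=d_{m-1}+d_m$, so that $\|D_m\|\lesssim(m+1)^2$. By (6.2),
$$\limsup_{\delta\to0}\sum_ma_m\,\omega(D_m)\lesssim\delta t^{-4}(t^2/\delta)^{5/2}\delta^{3/2}=t .\tag{6.9}$$
Since $h_m^2\le h_m+D_m$, it also follows that $\omega(Q(f_t)^2)$ stays bounded as $\delta\to0$.

We claim that $Y_m=h_m-\chi_m^{(i)}$ vanishes where $D_m=0$. Indeed, there $h_{m-1}$ and $h_m$ lie in $\{0,1\}$. If $h_m=1$, then $h_{m-1}=h_{m+1}=0$, so $k_m=1$ and $k_{m+1}=-1$. If $h_m=0$, then $k_m\le0$. This proves the claim. With $B_m=1\{D_m\ge1\}$ we conclude that
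$$Y_m=B_mY_m,\qquad B_m\le D_m,\qquad Y_m^2\lesssim D_m .$$

Suppose first that $\Phi$ involves only test functions of the form (6.7). The commutator of a weighted shift by $j$ with the projection onto $\varphi_0,\dots,\varphi_m$ has rank at most $|j|$. Hence $\|[\Phi_\delta,h_m]\|\le C_\Phi\delta$, uniformly in $m$. A bound of the same form holds for the spectral projections $\langle e^{i\theta(h_m-l)}\rangle_\theta$ of $h_m$. It then holds for $B_m$ too, since $D_m=0$ allows only a fixed finite set of values of $(h_{m-1},h_m,h_{m+1})$.

Commuting $B_m$ to the left and applying the Cauchy–Schwarz inequality, we get
$$|\omega(\Phi_\delta Y_m)|\lesssim\|\Phi_\delta\|\,\omega(D_m)+C_\Phi\,\delta\,\omega(D_m)^{1/2}.$$
Multiply by $a_m$, sum over $m$, and use (6.9) and (6.5). This proves the lemma for such $\Phi$. The functions (6.7) span a dense subspace of $L^1$, and $\omega(Q(f_t)^2)$ is bounded, so the general case follows by approximation. ∎

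*Proof of Proposition 6.1.* Take $\Phi=1$ in Lemma 6.4 and let $t\to0$. The two choices of $i$ give
$$\mathbb E(\rho^++\rho^-)=1=\mathbb E\rho^+ .$$
Thus $\rho^-=0$ almost everywhere, which means $\partial_2n=n\times\partial_1n$. It follows that $\Delta n=-2\,\partial_1n\times\partial_2n$ in the sense of distributions. By Wente's lemma [19], an $H^1_{\rm loc}$ function whose Laplacian is a Jacobian of $H^1_{\rm loc}$ functions is continuous. In stereographic charts, $\rho^-=0$ is the Cauchy–Riemann equation, so $n$ is holomorphic by Weyl's lemma. Hence $n$ is a texture, with $\rho=\rho^+$.

Now let $f$ be a real radial Schwartz function. By homogeneity, Lemma 6.4 holds with $f_t$ centered at any point $y$. We integrate it against $f(y)$ and use (6.6) to obtain
$$\lim_{t\to0}\limsup_{\delta\to0}\Big|\omega\big(\Phi_\delta Q(f*f_t)\big)-\mathbb E\Big[\Phi\int f\rho\Big]\Big|=0 .$$
The operators $Q(f*f_t)$ and $Q(f)$ have the same mean. Since $|\hat f_t|\le1$, the variance of the first is at most that of the second. By the Cauchy–Schwarz inequality,
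$$\Big|\mathbb E\Big[\Phi\int f(\rho-1)\Big]\Big|^2\le\mathbb E|\Phi|^2\ \liminf_{\delta\to0}\ \omega\Big(\big(Q(f)-\textstyle\int f\big)^2\Big).$$
The polynomials are dense in $C(\mathcal K)$, and (6.3) follows by duality. ∎

## 7. Proof of Theorem 2.1: Lower Bound

Let $\omega_\delta$ have energy $e(\delta,g)+o(\delta^{3/2})$. By the upper bound, these states satisfy (6.1). From any sequence $\delta\to0$ we can thus extract a subsequence along which Proposition 6.1 applies and the limit
$$\mathcal E_*=\lim\delta^{-3/2}\Big(2H(\omega_\delta)-\frac{\sqrt\pi}2\delta\Big)$$
exists. The expression is bounded below by (5.1) with $\kappa=\delta$.

Fix $A>0$, and let $f$ be a real radial Schwartz function with $|\hat f|^2\le x^{-1/2}-(x+A)^{-1/2}$. The variance of $Q(f)$ is
$$\delta^{-2}\int|\hat f(L\xi)|^2\,d\mu_{\omega_\delta}\le\delta^{-3/2}\int\big(x^{-1/2}-(x+A\delta)^{-1/2}\big)\,d\mu_{\omega_\delta}.$$
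By (6.3) and (5.1) with $\kappa=A\delta$, we get $\operatorname{Var}\int f\rho\le\mathcal E_*+A^{-1/2}$. Taking the supremum over $f$ yields
$$\int\big(x^{-1/2}-(x+A)^{-1/2}\big)\,d\nu_\rho\le\mathcal E_*+A^{-1/2}.$$
As $A\to\infty$, this becomes $\|\rho\|_{\rm C}^2\le\mathcal E_*$. Since $M(\omega_\delta)\to\mathbb En_3$, we conclude that
$$\lim\delta^{-3/2}\Big(e(\delta,g)-\frac{\sqrt\pi}4\delta\Big)\ge\frac12\|\rho\|_{\rm C}^2+b\,(1-\mathbb En_3)\ge c(b).\tag{7.1}$$
Together with Section 4 and Proposition 3.2, this proves Theorem 2.1. ∎

*Proof of Theorem 2.2.* By the upper bound, equality holds throughout (7.1), so the limiting texture is a minimizer. Using it as a competitor for another value $b'\ge0$ gives
$$c(b')\le c(b)+(b'-b)(1-M_*),\qquad M_*=\mathbb En_3 .$$
This yields the two bounds on $1-M_*$ in (2.4). Finally $c'(b+)>0$, because $c$ is concave and strictly increasing. ∎
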